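\documentclass[]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Sph}{S^2_\infty}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\del}{\partial}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\mb}{\mathbf}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\title{Depth and dimension for limit sets of leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

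\begin{document}

\begin{abstract}
Calegari asked how the depth of a leaf, in a finite depth foliation of a closed hyperbolic $3$-manifold, is related to the Hausdorff dimension of its limit set. Given a transverse flow of the kind supplied by Gabai and Mosher, we show that the dimension equals the critical exponent of the leaf's fundamental group, and is at least the dimension for any leaf in its closure. For arbitrary taut foliations, we prove analogues of the Ahlfors measure theorem and the Bishop--Jones theorem. The proofs use the fact that a single Cannon--Thurston map parameterizes the limit sets of all the leaves.
\end{abstract}
\maketitle

\section{Introduction}

Let $\FF$ be a cooriented taut foliation of a closed oriented hyperbolic $3$-manifold $M=\HH/G$, and let $\wt\FF$ be its lift to $\HH$. Each leaf $\lambda$ of $\wt\FF$ is a properly embedded plane, which accumulates on a compact set $\Lambda(\lambda)\subset\Sph$ called its \emph{limit set}. For a leaf $L$ of $\FF$, we write $d(L)$ for the Hausdorff dimension of the limit set of any lift of $L$. This article is about the size of these sets.

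If $L$ is compact, then $\Lambda(\lambda)$ is the limit set of a finitely generated Kleinian group, and much is known. Such a set is either the whole sphere or has area zero. This was Ahlfors' measure conjecture, settled by work of Canary \cite{Can}, Agol \cite{Ago} and Calegari--Gabai \cite{CG}. Bishop and Jones \cite{BJ} proved that it has dimension $2$ whenever the group is geometrically infinite. These theorems do not apply to noncompact leaves, whose fundamental groups may be trivial or infinitely generated.

The main general result is due to Fenley \cite{Fen98}. If $\FF$ is $\R$-covered, every limit set is $\Sph$. If $\FF$ has two-sided branching and some limit set is not $\Sph$, then all of them have dimension less than $2$. This leaves open the area and dimension for foliations with one-sided branching, and it does not compare one leaf with another.

The comparison is most natural when $\FF$ has \emph{finite depth}. This means that all leaves are proper and have uniformly bounded depth, where compact leaves have depth $0$, and $L$ has depth $k$ if the largest depth of a leaf in $\ol L\ssm L$ is $k-1$. Calegari asked what relationship, if any, holds between $d(L)$ and the depth of $L$ or of $\FF$ \cite[Question 10.3]{Cal02}. Our aim is to answer this question, and to settle the case of one-sided branching.

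\begin{remark*}
Our results on finite depth foliations assume that $\FF$ is transverse to a quasigeodesic almost pseudo-Anosov flow. For finite depth foliations, such a flow is provided by the Gabai--Mosher construction \cite{Mos96} and a theorem of Fenley--Mosher \cite{FM}; see the discussion of \cite[Corollary A]{Fen09}. Since the Gabai--Mosher construction has not been published in full, we keep the flow as an explicit hypothesis. Theorem \ref{thm:size} needs no such hypothesis.
\end{remark*}

\subsection{Results}
Our starting point is a theorem of Fenley, Landry and Taylor \cite{FLT}. A quasigeodesic almost pseudo-Anosov flow has a flowspace $\orb$ with a boundary circle $\del\orb$, and a Cannon--Thurston map $\mb e\colon\del\orb\to\Sph$ constructed by Frankel \cite{Fra} and Fenley \cite{Fen16}. They show that the limit set of every leaf of a transverse foliation is the image under $\mb e$ of a subset of $\del\orb$, which is read off from the shadow of the leaf in $\orb$. They use this to extend leaves continuously to infinity. We use it to compare limit sets, since shadows lie in a plane and can be separated from one another by lines.

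Write $\delta(H)$ for the critical exponent of a subgroup $H\le G$.

\begin{theorem}\label{thm:depth}
Let $\FF$ be a finite depth foliation with two-sided branching, transverse to a quasigeodesic almost pseudo-Anosov flow. For every leaf $L$,
\[
d(L)=\delta(\pi_1(L)),
\]
and this number is also the box dimension of the limit set. Moreover, $d(L')\le d(L)$ for every leaf $L'\subset\ol L$.
\end{theorem}

Without two-sided branching, $d(L)=2$ for all leaves, by Theorem \ref{thm:size} below. So in every case, the dimension is nondecreasing in the depth along each chain of leaves that accumulate on one another. In depth one we can say exactly when it increases.

\begin{corollary}[Strict increase in depth one]\label{cor:strict}
In the setting of Theorem \ref{thm:depth}, suppose that $\FF$ has depth one. Let $L$ be a noncompact leaf accumulating on a compact leaf $L'$, and let $W$ be the piece containing $L$ when $M$ is cut along the compact leaves. Then $d(L')<d(L)$ if and only if $W$ is not an interval bundle.
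\end{corollary}

The numerical value of the depth, by contrast, forces no increase. One can replace a compact leaf $S$ by a product $S\times[0,1]$, foliated transversely to the intervals and containing leaves of any prescribed depth. The new leaves have the same limit sets as $S$, and the old limit sets are unchanged. Thus every dimension that occurs at depth zero occurs at all depths. We do not determine when the inequality in Theorem \ref{thm:depth} is strict for foliations of depth two or more.

Our second theorem extends the measure and dimension theorems for Kleinian groups to leaves. The new case is that of one-sided branching.

\begin{theorem}\label{thm:size}
Let $\FF$ be any cooriented taut foliation of $M$, and let $\lambda$ be a leaf of $\wt\FF$.
\begin{enumerate}
\item Either $\Lambda(\lambda)=\Sph$, or $\Lambda(\lambda)$ has area zero.
\item $\Lambda(\lambda)$ is a proper subset of $\Sph$ of Hausdorff dimension $2$ if and only if $\FF$ has one-sided branching.
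\end{enumerate}
\end{theorem}

This gives a precise form to Fenley's analogy between foliations with one-sided branching and singly degenerate surface groups \cite{Fen09}.

\section{Sides of leaves and branching}

A leaf $\lambda$ of $\wt\FF$ separates $\HH$ into an open \emph{upper side} $\lambda^+$ and an open \emph{lower side} $\lambda^-$. We write $\mu\le\lambda$, and say that $\mu$ is \emph{below} $\lambda$, if $\lambda^+\subset\mu^+$. Two leaves that are not comparable in this order have either disjoint upper sides or disjoint lower sides. We say that $\FF$ \emph{branches upward} if the first possibility occurs for some pair of leaves, and \emph{branches downward} if the second does. The foliation is \emph{$\R$-covered}, has \emph{one-sided branching}, or has \emph{two-sided branching} when it branches in zero, one or two directions. This agrees with the usual definitions in terms of nonseparated leaves.

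By a \emph{translate} we always mean a translate by an element of $G$. Lifting a closed transversal that meets every leaf gives the following fact.
\begin{itemize}
\item[(T)] Given leaves $\lambda$ and $\mu$, some translate of $\mu$ is above $\lambda$ and some translate of $\mu$ is below $\lambda$.
\end{itemize}

We write $\Lambda(A)$ for the set of accumulation points in $\Sph$ of any $A\subset\HH$. The next lemma is essentially from \cite{Fen98}, and we include its short proof.

\begin{lemma}[Fenley]\label{lem:fenley}
\leavevmode
\begin{enumerate}
\item If $\FF$ does not branch downward, then $\Lambda(\lambda^+)=\Lambda(\lambda)$ for every leaf $\lambda$. If $\FF$ is $\R$-covered, then $\Lambda(\lambda)=\Sph$.
\item If $\FF$ has two-sided branching and some limit set is not $\Sph$, then every limit set has dimension less than $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\Lambda(\lambda^+)\ne\Lambda(\lambda)$, then $\lambda^+$ contains a hyperbolic half-space $P$. Some $g\in G$ maps the complement of $P$ into $P$. Then $g\lambda^-\subset\lambda^+$, so $\FF$ branches downward. For an $\R$-covered foliation, apply this to both sides of $\lambda$.

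(2) One side of some leaf, say the upper side, contains a hyperbolic half-space. By (T), so does the upper side of every leaf. Hence there are half-spaces $P_1,P_2$ contained in disjoint upper sides. A leaf that meets the upper side of another leaf is contained in it, so for each $g\in G$, any leaf $\lambda$ misses $gP_1$ or $gP_2$. As $G$ is cocompact, every disk in $\Sph$ therefore contains a disk of uniformly comparable radius that misses $\Lambda(\lambda)$. That is, $\Lambda(\lambda)$ is porous, and so it has dimension less than $2$.
\end{proof}

\section{Critical exponents}

Fix $o\in\HH$ and put $|g|=d(o,go)$. For a subsemigroup $S\subset G$, let $\delta(S)$ be the critical exponent of the series $\sum_{g\in S}e^{-s|g|}$, and let $\Lambda(S)=\Lambda(So)$. We will use three known results about subgroups $H\le G$.

\begin{itemize}
\item[(E1)] If $H$ is nonelementary and $K$ is a normal subgroup with $H/K$ amenable, then $\delta(K)=\delta(H)$ (Roblin \cite{Rob}).
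\item[(E2)] Every probability measure invariant under the geodesic flow on $T^1(\HH/H)$ has entropy at most $\delta(H)$ (Otal--Peign\'e \cite{OP}; for elementary $H$ the entropy is zero).
\item[(E3)] If $K\le H$ is convex cocompact and $\Lambda(K)\neq\Lambda(H)$, then $\delta(K)<\delta(H)$ (Dal'Bo--Otal--Peign\'e \cite{DOP}).
\end{itemize}

We also need the lower bound of Bishop and Jones \cite{BJ} in a form that covers semigroups. Versions of this are known, for instance from \cite{DSU}. Here is the argument.

\begin{lemma}\label{lem:BJ}
If $S\subset G$ is a subsemigroup and $0<s<\delta(S)$, then $S$ contains a finitely generated subsemigroup $S'$ with $\delta(S')\ge s$ and $\dim\Lambda(S')\ge s$. In particular, $\dim\Lambda(S)\ge\delta(S)$.
\end{lemma}

\begin{proof}
Fix $s<s'<s''<\delta(S)$. By compactness, there is a pair $(a,b)\in\Sph\times\Sph$ such that, for all neighborhoods $U$ of $a$ and $U'$ of $b$ in $\HH\cup\Sph$, the sum of $e^{-s''|g|}$ over
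\[
\{g\in S: go\in U,\ g^{-1}o\in U'\}
\]
diverges. For $h\in S$, the pair $(ha,b)$ has the same property. The stabilizer of $a$ in $G$ is trivial or cyclic, so it does not contain $S$. We may therefore assume that $a\ne b$, and take $U,U'$ with disjoint closures.

For infinitely many $R$, the displayed set has at least $e^{s'R}$ elements with $R-1\le|g|\le R$. Consider a broken geodesic through points $o,g_1o,g_1g_2o,\dots$, where each $g_i$ is one of these elements. Its angles are bounded below independently of $R$. So for large $R$ it stays within a distance $C$ of a geodesic ray, with $C$ independent of $R$.

Discard all but a definite proportion of these elements, so that the remaining set $T$ has its points $go$ pairwise much farther apart than $C$. Then $T$ generates a free semigroup $S'$. Two infinite words in $T$ that first differ in the $n$th letter converge to points of $\Sph$ at visual distance at least $ce^{-nR}$, for some $c>0$. Counting words, and applying the mass distribution principle, shows that $\delta(S')$ and $\dim\Lambda(S')$ are both at least $(\log\#T)/R$. This exceeds $s$ for large $R$.
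\end{proof}

\section{Shadows and limit sets}

In this section, $\FF$ is positively transverse to a quasigeodesic almost pseudo-Anosov flow $\phi$. We begin with what we need about $\phi$, most of which is collected in \cite{FLT}.

The flowspace $\orb$ is the plane of orbits of the lifted flow. It carries stable and unstable singular foliations, and it compactifies to a closed disk $\ol\orb=\orb\cup\del\orb$. A \emph{slice} is a properly embedded line in a stable or unstable leaf. It has two distinct ideal endpoints in $\del\orb$.

\begin{itemize}
\item[(F1)] Sending an orbit to its backward endpoint extends to a continuous equivariant map $\mb e^-\colon\ol\orb\to\Sph$, which is constant on unstable leaves. Its restriction to $\del\orb$ is the surjection $\mb e$ \cite{Fra,Fen16}.
\item[(F2)] A point of $\del\orb$ that is not an ideal endpoint of an unstable leaf has a neighborhood basis of half-disks cut off by unstable leaves \cite[Proposition 3.33]{Fen12}.
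\item[(F3)] The flow is transitive \cite{Mos92}, so the translates of any slice are dense in $\orb$ (see \cite{BM}). The action of $G$ on $\del\orb$ is minimal \cite{LMT}.
\item[(F4)] The set of points of $\Sph$ with more than one preimage under $\mb e$ has area zero \cite{FMP}.
\end{itemize}

The \emph{shadow} $\Omega_\lambda\subset\orb$ of a leaf $\lambda$ is the open connected set of orbits that cross $\lambda$. Each of these orbits crosses exactly once, from $\lambda^-$ to $\lambda^+$. Let $\ol\Omega_\lambda$ be the closure of the shadow in $\ol\orb$, and put $\del_\infty\Omega_\lambda=\ol\Omega_\lambda\cap\del\orb$.

\begin{itemize}
\item[(F5)] Each component of $\orb\ssm\ol\Omega_\lambda$ is a half-plane bounded by a slice in the frontier of $\Omega_\lambda$. The orbits in this slice lie in $\lambda^-$ if it is stable, and in $\lambda^+$ if it is unstable \cite{Fen09,LMT,FLT}.
\item[(F6)] $\Lambda(\lambda)\subset\mb e(\del_\infty\Omega_\lambda)$. This is a consequence of the main theorem of \cite{FLT}.
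\end{itemize}

Our first application concerns leaves on different branches.

\begin{lemma}\label{lem:null}
If $\lambda_1$ and $\lambda_2$ have disjoint upper sides, then $\Lambda(\lambda_1)\cap\Lambda(\lambda_2)$ has area zero, and $\Lambda(\lambda_1)\ne\Sph$.
\end{lemma}

\begin{proof}
An orbit crossing both leaves would eventually lie in both upper sides, so the two shadows are disjoint. By (F5), a slice separates them. Its endpoints cut $\del\orb$ into closed arcs $I_1,I_2$, and (F6) gives $\Lambda(\lambda_i)\subset\mb e(I_i)$. By (F4), the set $\mb e(I_1)\cap\mb e(I_2)$ has area zero. Finitely many translates of $I_2$ cover $\del\orb$ by (F3), so $\mb e(I_2)$ has positive area. Hence $\mb e(I_1)\ne\Sph$.
\end{proof}

Next we show that the translates of one slice suffice to tell the fibers of $\mb e$ apart.

\begin{lemma}\label{lem:separate}
Let $l$ be an unstable slice, and let $x,x'\in\del\orb$ satisfy $\mb e(x)\ne\mb e(x')$. Then $x$ and $x'$ lie in different complementary components of the closure of some translate of $l$.
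\end{lemma}

\begin{proof}
Choose disjoint closed disks $B,B'\subset\Sph$ centered at $\mb e(x)$ and $\mb e(x')$. If $x$ is an ideal endpoint of an unstable leaf $k$, let $N$ be the closure of $k$. Otherwise, let $N$ be the closure of the union of an unstable leaf $k$ and a small half-disk about $x$ that it cuts off, as in (F2). In both cases, $N$ is a connected set containing $x$ and $k$, and we can arrange that $\mb e^-(N)\subset B$. Choose $k'$ and $N'$ similarly for $x'$.

The unstable leaf space is a possibly non-Hausdorff tree. So $k$ is joined to $k'$ by a finite sequence of closed intervals, where the last leaf of each is nonseparated from the first leaf of the next, and every interior leaf separates $k$ from $k'$. By continuity, $\mb e^-$ takes equal values on nonseparated leaves. It therefore traces a path from $B$ to $B'$ along these intervals, and this path must leave $B\cup B'$.

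It follows that there is a short arc $\sigma\subset\orb$, transverse to the unstable foliation and away from singular points, such that $\mb e^-(\sigma)$ misses $B\cup B'$ and every unstable leaf through $\sigma$ separates $k$ from $k'$. By (F3), some translate $gl$ crosses the interior of $\sigma$. It separates the leaves through the two ends of $\sigma$, and so it separates $k$ from $k'$. Its closure misses $N\cup N'$, because $\mb e^-$ maps that closure to a point outside $B\cup B'$. Hence it separates $x$ from $x'$.
\end{proof}

This lets us control the convex hulls of limit sets.

\begin{proposition}\label{prop:hull}
If $\FF$ has two-sided branching, there is a $D$ such that, for every leaf $\lambda$, each geodesic with both endpoints in $\Lambda(\lambda)$ lies within distance $D$ of $\lambda$.
\end{proposition}

\begin{proof}
Suppose not. After translating, we find leaves $\lambda_n$ with $d(o,\lambda_n)\to\infty$ whose limit sets have diameter bounded below. The hypotheses are symmetric under reversing the coorientation and the flow, so we may assume that $o\in\lambda_n^+$ for all $n$. By (F6), after passing to a subsequence there are $x_n,x_n'\in\del_\infty\Omega_{\lambda_n}$ converging to points $x,x'$ with $\mb e(x)\ne\mb e(x')$.

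Choose leaves $\mu,\mu'$ with disjoint lower sides. Their shadows are disjoint, so $\Omega_{\mu'}$ lies in a half-plane bounded by a frontier slice $l$ of $\Omega_\mu$. The orbits in this closed half-plane form a connected set that misses $\mu$ and contains $\mu'\subset\mu^+$. Thus the orbits in $l$ lie in $\mu^+$, and $l$ is unstable by (F5). By Lemma \ref{lem:separate}, after translating $\mu$ we may assume that $l$ separates $x$ from $x'$.

Take $n$ large. Then $\lambda_n^+$ contains a ball about $o$ that meets $\mu$, so $\mu\subset\lambda_n^+$. Also $l$ separates $x_n$ from $x_n'$, so the connected set $\Omega_{\lambda_n}$ meets $l$. Being open, it meets $\Omega_\mu$ as well. An orbit in $\Omega_{\lambda_n}\cap\Omega_\mu$ crosses $\lambda_n$ before $\mu$, because $\mu\subset\lambda_n^+$. Therefore $\lambda_n\subset\mu^-$. But an orbit in $\Omega_{\lambda_n}\cap l$ crosses $\lambda_n$ and is contained in $\mu^+$, a contradiction.
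\end{proof}

\section{Limits of leaves and finite depth}

Now let $\FF$ be as in Theorem \ref{thm:depth}. Fix a leaf $L$ and a lift $\lambda$. For $A\subset\HH$, let $G_A$ be the stabilizer of $A$ in $G$, so that $G_\lambda=\pi_1(L)$.

The closure $\ol L$ is a finite union of leaves. Indeed, $\ol L\ssm L$ is closed since $L$ is proper, and it is the frontier of its complementary component that contains $L$. By Dippolito's theory \cite[Section 5.2]{CC}, this frontier is the closure of finitely many leaves. These have smaller depth, so the claim follows by induction.

Consequently, $\ol L$ meets each transversal in a countable closed set. The Cantor--Bendixson rank of a point of this set depends only on its leaf, and we call it the \emph{rank} of the leaf and of its lifts. There are finitely many ranks, all finite, and $L$ is the only leaf of rank $0$.

Let $\VV$ be the set of nonempty limits of sequences of translates of $\lambda$, in the Chabauty topology on closed subsets of $\HH$. Such a limit may consist of many leaves. To describe it, take a leaf $\mu$ and a positive transversal $\tau$ with $\tau(0)\in\mu$, and let $\mu_t$ be the leaf through $\tau(t)$. Let $V_-(\mu)$ be the union of all leaves that are limits of $\mu_t$ as $t\nearrow0$. Define $V_+(\mu)$ in the same way using $t\searrow0$. These sets do not depend on $\tau$, and they are invariant under $G_\mu$.

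\begin{lemma}\label{lem:limits}
Every $V\in\VV$ is a translate of $\lambda$, or has the form $V_\pm(\mu)$, where $\mu$ is a lift of a leaf of $\ol L$ on which translates of $\lambda$ accumulate from the corresponding side. All such sets belong to $\VV$. In particular, $\VV$ is countable.
\end{lemma}

\begin{proof}
Suppose $g_n\lambda\to V$, and let $\mu\subset V$ be a leaf. Then $g_n\lambda=\mu_{t_n}$ for large $n$, where $t_n\to0$. After passing to a subsequence, either all $t_n$ are zero, and $V=\mu$ is a translate of $\lambda$, or all have the same sign, say negative.

In the second case, let $\nu\subset V$ be a leaf and $\tau'$ a transversal through it. Then $\tau'$ meets $\mu_{t_n}$ for large $n$. The leaf space is a simply connected $1$-manifold, so the leaves meeting both $\tau$ and $\tau'$ form an interval. Hence $\tau'$ meets $\mu_t$ for all small $t<0$, and these leaves converge to $\nu$ from below. So $V=V_-(\mu)$. The same argument shows that $\mu_{t_n}\to V_-(\mu)$ for every sequence $t_n\nearrow0$, which gives the converse.
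\end{proof}

The stabilizer of a limit can be much larger than that of any of its leaves. Nevertheless, it grows no faster than $G_\lambda$.

\begin{lemma}\label{lem:exponent}
For every $V\in\VV$, we have $\delta(G_V)\le\delta(G_\lambda)$.
\end{lemma}

\begin{proof}
This is clear for translates of $\lambda$. Otherwise, say that $V=V_-(\mu)$; the other sign is treated in the same way. Let $r=r(V)$ be the largest rank that occurs among the leaves $\mu_t$ for $t<0$ arbitrarily close to $0$. We induct on $r$, and we may assume that $G_V$ is nonelementary.

An accumulation point of leaves of rank $r$ has larger rank. So the small parameters $t<0$ of rank $r$ form a single increasing sequence converging to $0$. Call the corresponding leaves $\nu_1,\nu_2,\dots$.

An element $g\in G_V$ takes $\mu$ to a leaf of $V$. By the proof of Lemma \ref{lem:limits}, the leaves just below $g\mu$ are again the leaves $\mu_t$ for small $t<0$. Since $g$ preserves order and rank, there is an integer $k(g)$ with $g\nu_j=\nu_{j+k(g)}$ for all large $j$. The map $k\colon G_V\to\Z$ is a homomorphism, and its kernel $K$ satisfies $\delta(K)=\delta(G_V)$ by (E1). Each finite subset of $K$ stabilizes $\nu_j$ for all large $j$. Lemma \ref{lem:BJ} now gives
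\[
\delta(G_V)=\delta(K)\le\sup_j\delta(G_{\nu_j}).
\]

If $r=0$, each $\nu_j$ is a translate of $\lambda$ and we are done. If $r>0$, translates of $\lambda$ accumulate on $\nu_j$ from at least one side. The corresponding set $V'=V_\pm(\nu_j)$ lies in $\VV$ and is invariant under $G_{\nu_j}$. Since $\nu_j$ has rank $r$, we have $r(V')<r$. By induction, $\delta(G_{\nu_j})\le\delta(G_{V'})\le\delta(G_\lambda)$.
\end{proof}

We can now prove the first theorem.

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Since $\Lambda(G_\lambda)\subset\Lambda(\lambda)$, Lemma \ref{lem:BJ} gives $d(L)\ge\delta(G_\lambda)$. It remains to bound the upper box dimension by $\delta(G_\lambda)$, and we do this through the entropy of the geodesic flow. We may assume that $\Lambda(\lambda)$ has at least two points.

Let $D$ be as in Proposition \ref{prop:hull}. Write $\gamma_v$ for the geodesic tangent to $v\in T^1\HH$, and set
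\[
Y=\{(v,V)\in T^1\HH\times\VV : d(\gamma_v(t),V)\le D\text{ for all }t\in\R\}\,/\,G.
\]
The defining condition is closed, and the elements of $\VV$ that meet a given closed ball form a compact set. Hence $Y$ is a compact metrizable space, and the geodesic flow acts on it through the first coordinate. Its image $E\subset T^1M$ is compact and invariant. By Proposition \ref{prop:hull}, $E$ contains the projection of every geodesic with both endpoints in $\Lambda(\lambda)$. Let $h$ be the topological entropy of the geodesic flow on $E$.

We first claim that the upper box dimension of $\Lambda(\lambda)$ is at most $h$. Put a point $q\in\Lambda(\lambda)$ at infinity in the upper half-space model. For $p\in\Lambda(\lambda)\ssm\{q\}$, let $v_p$ be the downward unit vector at height $1$ above $p$. It projects into $E$. At time $t$, the geodesics of $v_p$ and $v_{p'}$ are at horospherical distance $e^t|p-p'|$. Fix $\epsilon$ small compared with the injectivity radius of $M$. Then any $\epsilon e^{-R}$-separated subset of $\Lambda(\lambda)\ssm\{q\}$ of diameter at most $\epsilon$ gives a subset of $E$ that is $\epsilon/2$-separated by the flow within time $R$. So every compact subset of $\Lambda(\lambda)\ssm\{q\}$ has upper box dimension at most $h$. Using two choices of $q$ proves the claim.

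Next we claim that $h\le\delta(G_\lambda)$. By the variational principle, it is enough to bound the entropy of an ergodic invariant probability measure $m$ on $E$. As $Y$ is compact, $m$ lifts to an ergodic invariant probability measure $\hat m$ on $Y$, whose entropy is at least that of $m$. By Lemma \ref{lem:limits}, the $G$-orbit of the second coordinate divides $Y$ into countably many invariant Borel sets, so one of them has full measure. The set corresponding to the orbit of $V$ is identified with an invariant subset of $T^1(\HH/G_V)$. By (E2) and Lemma \ref{lem:exponent}, the entropy of $\hat m$ is at most $\delta(G_V)\le\delta(G_\lambda)$.

Thus the Hausdorff and box dimensions of $\Lambda(\lambda)$ both equal $\delta(G_\lambda)$. Finally, let $\lambda'$ be a lift of a leaf $L'\subset\ol L\ssm L$. One of the sets $V_\pm(\lambda')$ belongs to $\VV$, and its stabilizer contains $G_{\lambda'}$. Applying the formula just proved to $L'$, and then Lemma \ref{lem:exponent}, we obtain
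\[
d(L')=\delta(G_{\lambda'})\le\delta(G_\lambda)=d(L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strict}]
Since $\FF$ has depth one, the interior of $W$ fibers over the circle with fiber $L$. So $\pi_1(L)$ is normal in $\pi_1(W)$ with quotient $\Z$, and $d(L)=\delta(\pi_1(W))$ by Theorem \ref{thm:depth} and (E1). The leaf $L'$ is a boundary component of $W$, and $\pi_1(L')$ is convex cocompact by Proposition \ref{prop:hull}.

If $W$ is an interval bundle, then $\pi_1(L')$ has finite index in $\pi_1(W)$, and the two exponents agree. Otherwise it has infinite index \cite[Chapter 10]{Hem}. A convex cocompact subgroup of $G$ has finite index in the stabilizer of its limit set, so the two groups have different limit sets. Now (E3) gives $d(L')=\delta(\pi_1(L'))<\delta(\pi_1(W))=d(L)$.
\end{proof}

\section{One-sided branching}

Suppose now that $\FF$ has one-sided branching. Calegari showed that $\FF$ is transverse to a pseudo-Anosov flow \cite{Cal03}, and Fenley showed that this flow is quasigeodesic \cite{Fen12}. So Lemma \ref{lem:null} is available.

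Choose the coorientation so that $\FF$ branches upward and not downward. Then two leaves whose upper sides meet are comparable. By Lemma \ref{lem:fenley}(1),
\begin{equation}\label{eq:nest}
\mu\le\lambda\quad\Longrightarrow\quad\Lambda(\lambda)\subset\Lambda(\mu).
\end{equation}

Any two leaves have a common lower bound. Indeed, the leaves below a given leaf are totally ordered, so having a common lower bound is an equivalence relation. Its classes are open in the connected leaf space, so there is only one class. Combining this with (T) gives the following.
\begin{itemize}
\item[(B)] For every leaf $\lambda$, each compact subset of $\HH$ lies in the upper side of a translate of $\lambda$.
\end{itemize}

\begin{proposition}\label{prop:area}
Every limit set $\Lambda(\lambda)$ has area zero.
\end{proposition}

\begin{proof}
Suppose that $\Lambda(\lambda)$ has positive area. By (T), there are translates $\lambda_1,\lambda_2$ of $\lambda$ with disjoint upper sides, and a translate $\lambda_0$ below both. By Lemma \ref{lem:null}, the closed set $\Lambda(\lambda_0)$ is not all of $\Sph$. Let $N$ be the union of the sets $\Lambda(\mu)\cap\Lambda(\mu')$, over all pairs of translates of $\lambda$ with disjoint upper sides. By the same lemma, $N$ has area zero.

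Let $\nu_y$ be the visual probability measure at $y\in\HH$. For a unit vector $v$ based at $y$, whose geodesic has backward and forward endpoints $v^-$ and $v^+$, define
\[
f(v)=\inf\{\nu_y(\Lambda(\mu)) : \mu\text{ is a translate of }\lambda\text{ with }v^-,v^+\in\Lambda(\mu)\},
\]
with $f(v)=1$ if there is no such $\mu$. This Borel function is $G$-invariant, so it descends to $T^1M$.

Consider the vectors $v$ such that $v^+\in\Lambda(\lambda_1)\ssm N$ is a density point of $\Lambda(\lambda_1)$, and $v^-\in\Lambda(\lambda_2)\ssm N$. They form a set of positive Liouville measure. For such $v$, both endpoints lie in $\Lambda(\lambda_0)$ by \eqref{eq:nest}, so $f(v)<1$.

Let $\mu$ be any translate of $\lambda$ with $v^-,v^+\in\Lambda(\mu)$. Since $v^+\notin N$, the leaves $\mu$ and $\lambda_1$ are comparable. If $\mu$ were above $\lambda_1$, then $\mu$ and $\lambda_2$ would have disjoint upper sides, forcing $v^-\in N$. So $\mu\le\lambda_1$, and $\Lambda(\mu)\supset\Lambda(\lambda_1)$. Therefore
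\[
f(\gamma_v'(t))\ge\nu_{\gamma_v(t)}(\Lambda(\lambda_1)),
\]
and the right side tends to $1$ as $t\to\infty$ because $v^+$ is a density point.

For some $c<1$, we have thus found a positive measure set of vectors in $\{f<c\}\subset T^1M$ whose orbits eventually leave $\{f<c\}$ for good. This contradicts Poincar\'e recurrence.
\end{proof}

\begin{proposition}\label{prop:two}
Every limit set $\Lambda(\lambda)$ has Hausdorff dimension $2$.
\end{proposition}

\begin{proof}
Let $B$ be a closed ball about $o$ whose translates cover $\HH$. By (B), after translating $\lambda$ we may assume that $B\subset\lambda^+$. The set
\[
S=\{g\in G: g\lambda\ge\lambda\}
\]
is a semigroup with $So\subset\lambda^+$. So $\Lambda(S)\subset\Lambda(\lambda^+)=\Lambda(\lambda)$, and by Lemma \ref{lem:BJ} it suffices to show that $\sum_{g\in S}e^{-2|g|}$ diverges.

Suppose that it converges. Let $C=S\cup S^{-1}$, which is the set of $g$ such that $g\lambda$ is comparable to $\lambda$. Since $|g^{-1}|=|g|$, the series converges over $C$, and hence over $hC$ for each $h\in G$. The rays from $o$ that meet $gB$ have visual measure $O(e^{-2|g|})$. By the Borel--Cantelli lemma, there is a ray $\rho$ from $o$ which, for every $h\in G$, meets only finitely many of the balls $gB$ with $g\in hC$.

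If $gB$ meets $h\lambda^+$, then $g\lambda^+$ meets $h\lambda^+$, so $g\in hC$. Hence $\rho\cap h\lambda^+$ is bounded for every $h$. Using (B), choose $h_n\in G$ so that $h_n\lambda^+$ contains the ball of radius $n$ about $o$. Then $h_n\lambda$ is comparable to $\lambda$, and for large $n$ it is below $\lambda$. The ray $\rho$ must cross $h_n\lambda$, at a point $y_n$ with $d(o,y_n)\ge n$.

Choose $g_n$ with $y_n\in g_nB$. Then $g_n\lambda^+$ contains the point $y_n\in h_n\lambda$, so $g_n\lambda\le h_n\lambda\le\lambda$. Thus $g_n\in C$ for all large $n$. Since $|g_n|\to\infty$, the ray $\rho$ meets infinitely many balls $gB$ with $g\in C$, contrary to its choice.
\end{proof}

It remains to put the cases together.

\begin{proof}[Proof of Theorem \ref{thm:size}]
If $\FF$ is $\R$-covered, then $\Lambda(\lambda)=\Sph$ by Lemma \ref{lem:fenley}(1). If $\FF$ has two-sided branching, then by Lemma \ref{lem:fenley}(2), either $\Lambda(\lambda)=\Sph$, or $\Lambda(\lambda)$ has dimension less than $2$ and hence area zero. If $\FF$ has one-sided branching, then $\Lambda(\lambda)$ has area zero and dimension $2$, by Propositions \ref{prop:area} and \ref{prop:two}. Both statements follow.
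\end{proof}

\end{document}
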